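# Almost nonpositive curvature and the heat kernel at the cut locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Barilari, Boscain and Neel, the heat kernel exceeds the Euclidean order $t^{-n/2}e^{-d^2/4t}$ whenever a minimizing geodesic is conjugate. We show that $S^2$ is the only closed manifold on which this happens for every Riemannian metric. On every other one there are metrics for which the Euclidean order holds uniformly at all pairs of points. This follows from a geometric theorem: every closed manifold of dimension at least three has metrics with sectional curvature at most $1$ and arbitrarily small diameter. In dimension three this is due to Gromov, Buser–Gromoll and Bavard.

## 1 Introduction

The small time behavior of a heat kernel changes where the cut locus meets the conjugate locus. The local theory of this phenomenon is well developed. Here we address the global question: on which manifolds is it unavoidable?

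Let $M$ be a closed connected smooth $n$-manifold with a Riemannian metric $g$, distance $d$ and a smooth volume $\mu$. Let $p_t(x,y)$ be the heat kernel of $\Delta=\operatorname{div}_\mu\nabla$. The relevant earlier results are the following.

- **Without conjugacy.** If no minimizing geodesic from $x$ to $y$ is conjugate, then $p_t(x,y)\sim Ct^{-n/2}e^{-d^2(x,y)/4t}$. This is due to Molchanov [Mo].

- **With conjugacy.** If one of them is conjugate, then for small $t$
$$p_t(x,y)\ge C\,t^{-n/2-1/4}e^{-d^2(x,y)/4t}. \tag{1}$$
This is due to Barilari, Boscain and Neel [BBN, Corollary 2]. Generic exponents in low dimension are found in [BBCN], and complete expansions in [IT, NS].

- **From one base point.** For every metric on $S^2$, each point is the origin of a conjugate minimizing geodesic (Myers [My]; see also [W]). On every other closed manifold, Weinstein [W] constructed a metric and *one* point for which this fails, disproving a conjecture of Rauch. His theorem says nothing about the other points.

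- **Under an upper curvature bound.** If $\sec\le1$ and $\operatorname{diam}<\pi$, no minimizing geodesic is conjugate. Gromov [G] discovered that $S^3$ has metrics with $\sec\le 1$ and arbitrarily small diameter, and Buser and Gromoll [BG] gave the details. Bavard [Ba] extended this to closed 3-manifolds.

Manifolds with this last property are said to admit *almost nonpositive curvature*. Special families are known in higher dimensions (products, for instance; see also work of Galaz-García and Tuschmann). To our knowledge, it was not known for any $n\ge4$ whether the property restricts the topology.

We show that it does not. The main result is Theorem 13 in Section 5, which bounds the whole curvature operator. We state here its two principal consequences.

**Corollary 1.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. For every $\varepsilon>0$ there is a Riemannian metric on $M$ with $\sec\le1$ and $\operatorname{diam}\le\varepsilon$.*

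Following [LV], call a metric *nonfocal* if no minimizing geodesic has conjugate endpoints.

**Corollary 2.** *For a closed connected smooth $n$-manifold $M$ the following are equivalent.*

*(i) There is a metric on $M$ such that, for some $C$,*
$$C^{-1}t^{-n/2}e^{-d^2(x,y)/4t}\le p_t(x,y)\le C\,t^{-n/2}e^{-d^2(x,y)/4t}\qquad(x,y\in M,\ 0<t\le1). \tag{2}$$

*(ii) There is a nonempty $C^2$-open set of nonfocal metrics on $M$.*

*(iii) $M$ is not diffeomorphic to $S^2$.*

Thus Weinstein's theorem holds at all base points simultaneously.

The idea of shortening a closed geodesic by Dehn surgery comes from the three-dimensional work [G, BG, Ba]. Section 3 proves the version we need, and no novelty is claimed for that idea.

In higher dimensions the surgery is performed along submanifolds $S^1\times P$ of codimension two, and it shortens only the circle factor. Two difficulties arise. Such submanifolds generally intersect each other, and an arbitrary metric contains none with a product neighborhood. We make them disjoint by placing them in interleaved hypersurfaces. We make them almost products by taking $P$ of size $\sqrt\sigma$, where $\sigma$ is their spacing. The resulting metric has curvature at most $C\sigma^{-3/2}$ and diameter at most $C\sigma$, and it remains to rescale.

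*Remark.* Corollary 2 is Riemannian by nature. On a properly sub-Riemannian manifold, (2) already fails on the diagonal. We make no claim about abnormal minimizers.

### 1.1 Structure of the paper

Section 2 collects preliminaries and defines the tubes in which the metric is changed. Section 3 shortens the circles of a tube without changing the topology. Section 4 places tubes in an arbitrary manifold. Section 5 proves the main theorem and the corollaries, and Section 6 gives examples.

## 2 Riemannian geometry and the heat kernel

### 2.1 Notation

Let $\kappa(g)$ be the supremum of the eigenvalues of the curvature operator, normalized to be $1$ on the unit sphere. Then $\sec\le\kappa(g)$ and $\kappa(a^2g)=a^{-2}\kappa(g)$. For a product, $\kappa(g_1+g_2)\le\max\{\kappa(g_1),\kappa(g_2),0\}$.

We write $S_L=\mathbb R/L\mathbb Z$ and $D_a=\{z\in\mathbb R^2:|z|\le a\}$. The positive constants $c,C$ may change from line to line. They never depend on the small parameters $\delta,r,\rho,\sigma$.

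### 2.2 The heat kernel

The hinged energy function is $h_{x,y}(z)=\frac12\big(d^2(x,z)+d^2(z,y)\big)$. Besides (1), we use the following known facts.

**Theorem 3.** *Let $M$ be a closed Riemannian manifold with a smooth volume.*

*(i) $4t\log p_t\to-d^2$ uniformly on $M\times M$ as $t\to0$.*

*(ii) On $\{(x,y):y\notin\operatorname{Cut}(x)\}$ one has $p_t=t^{-n/2}e^{-d^2/4t}(c_0+O(t))$, uniformly on compact subsets, with $c_0$ smooth and positive.*

*(iii) The minimum of $h_{x,y}$ is $d^2(x,y)/4$, and it is attained exactly at the midpoints of the minimizing geodesics. The function is smooth near each midpoint. Its Hessian there is degenerate if and only if that geodesic is conjugate.*

For (i) and (ii) see [V], [H, Chapter 5] and [NS]. For (iii) see [BBN, Sections 3 and 4.2]; the case $x=y$ is immediate.

### 2.3 Tubes

**Definition 4.** A *$\delta$-tube* in a Riemannian $n$-manifold $(X,g)$ is an embedding $\Phi:S_L\times D_2\times P\to X$, where $(P,g_P)$ is a closed Riemannian $(n-3)$-manifold, such that
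$$L\ge1/\delta,\qquad |\mathrm{Rm}(g_P)|\le\delta,\qquad \|\Phi^*g-g_0\|_{C^2(g_0)}\le\delta .$$
Here $g_0=ds^2+|dz|^2+g_P$, and $P$ is a finite set when $n=3$. The *orbits* of the tube are the circles $\Phi(S_L\times\{0\}\times\{p\})$.

Fix a cutoff $\chi$ on $D_2$ that vanishes near $D_1$ and equals $1$ near $\partial D_2$. To *straighten* a tube is to replace $\Phi^*g$ by $g_0+\chi(\Phi^*g-g_0)$. The new metric is $C\delta$-close to $g_0$ in $C^2$, so for small $\delta$ it satisfies $|\mathrm{Rm}|\le C\delta$ on the tube. It equals $g_0$ near the *inner part* $S_L\times D_1\times P$.

A submanifold has *thickness at least $a$* if its normal exponential map embeds the disc bundle of radius $a$ in the interior of the ambient manifold.

**Lemma 5.** *Let $(X,g)$ be locally isometric to a fixed compact Riemannian manifold, and fix $A>0$. Let $0<r\le\rho\le1$ and $\eta\le1$. Let $\psi:S_\ell\times P\to X$ be an embedding of codimension two, with $\ell\ge1/A$ and an orthonormal normal frame $\nu_1,\nu_2$. Suppose that, for a product metric $\bar g=ds^2+g_P$,*

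*(i) $|\psi^*g-\bar g|\le\eta$ and $|\mathrm{Rm}(\bar g)|\le A\rho^{-2}$;*

*(ii) $|\nabla^kd\psi|+|\nabla^k\nu_i|\le A\rho^{-k}$ for $k=1,2,3$;*

*(iii) the image of $\psi$ has thickness at least $2r$.*

*Then its tubular neighborhood of radius $2r$ is a $C(\eta+r/\rho)$-tube for the metric $r^{-2}g$, with orbits $\psi(S_\ell\times\{p\})$.*

*Proof.* For $|z|\le2r$ put $\Phi(q,z)=\exp_{\psi(q)}(z_1\nu_1+z_2\nu_2)$ and $E=\Phi^*g-\bar g-|dz|^2$. By (ii) and the chain rule, $|\nabla^kE|\le C\rho^{-k}$ for $k=1,2$. At $z=0$ we have $|E|\le\eta$, so $|E|\le\eta+Cr/\rho$ everywhere. Multiplying all metrics by $r^{-2}$ multiplies the norm of the $k$-th derivative by $r^k$. It also replaces $\ell$ by $\ell/r$, and the curvature bound by $Ar^2/\rho^2$. ∎

## 3 Shortening a circle

We construct a metric of bounded diameter and small upper curvature bound on a long solid torus, leaving it flat near the boundary. A first filling achieves this but changes the topology. We then correct the topology in two steps.

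### 3.1 A Dehn filling

On the boundary of the flat solid torus $S_L\times D_1$, let $\mathfrak m$ be the class of $\partial D_1$ and $\mathfrak l$ the class of $S_L$.

**Lemma 6.** *Let $L,\varepsilon>0$. For every integer $N$ with $|N|$ large enough, there is a Riemannian solid torus with $\kappa\le\varepsilon$ and $\operatorname{diam}\le5$ that has the same boundary collar as $S_L\times D_1$, and in which $N\mathfrak m+\mathfrak l$ bounds a disc.*

*Proof.* Assume $|N|\ge4$. Smooth the corner of $\max\{u,(u+1)/|N|\}$ to obtain a convex function $f$ on $[-1,1]$, equal to $u$ for $u\ge1/2$ and to $(u+1)/|N|$ near $-1$. Fix a smooth function $\beta$ equal to $1$ for $u\le1/2$ and to $0$ for $u\ge3/4$. On $(-1,1]\times S_{2\pi}\times S_L$ consider
$$du^2+f(u)^2d\varphi^2+\big(ds-b\,\beta(u)\,d\varphi\big)^2,\qquad b=\frac{L}{2\pi N}.$$

For $u\ge3/4$ this is the required collar. For $u\ge1/2$ it converges smoothly to a flat metric as $|N|\to\infty$. For $u\le1/2$, in the variables $\alpha=\varphi/N$ and $s'=s-b\varphi$, it equals
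$$du^2+N^2f^2d\alpha^2+ds'^2 .$$
This is the product of a line with a surface of curvature $-f''/f\le0$. Hence $\kappa\le\varepsilon$ for large $|N|$.

The lattice of the torus is generated by $N\mathfrak m+\mathfrak l$ and $\mathfrak m$. These act by
$$(\alpha,s')\mapsto(\alpha+2\pi,s'),\qquad(\alpha,s')\mapsto(\alpha+2\pi/N,\ s'-L/N).$$
Near $u=-1$ we have $|N|f=u+1$. There the manifold is a Euclidean solid cylinder with its axis removed, divided by a screw motion. Adding the axis gives a smooth solid torus in which $N\mathfrak m+\mathfrak l$ bounds a disc. Its core has length $L/|N|$, and every point is within distance $2$ of the core. ∎

### 3.2 A dense curve

Fix a metric on a closed disc $\Sigma$ that is a product near the boundary, with $\partial\Sigma$ of length $1$.

**Lemma 7.** *For small $\sigma$ there is an embedded closed curve $K\subset\Sigma\times S_\sigma$ such that*

*(i) $K$ is isotopic to $\{\mathrm{pt}\}\times S_\sigma$;*

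*(ii) every point is within distance $C\sigma$ of $K$;*

*(iii) $K$ has length at least $c$ and thickness at least $c\sigma$, and each derivative of its arclength parametrization is bounded uniformly in $\sigma$.*

*Proof.* Identify $\Sigma$ with the unit disc of $\mathbb C$ and consider the spirals
$$a_0(t)=(1-\sigma-\sigma t)e^{2\pi it},\qquad 0\le t\le\lfloor 7/(8\sigma)\rfloor,$$
$$a_2(t)=\tfrac14+(\tfrac12-\sigma t)e^{2\pi it},\qquad 0\le t\le\lfloor7/(16\sigma)\rfloor.$$
The first passes within $C\sigma$ of every point with $|w|\ge1/8$. The second passes within $C\sigma$ of every point with $|w|\le1/8$.

Call the first and last portions of each spiral, of parameter length $1/100$, its *ends*. As $\sigma\to0$, the four ends converge smoothly to disjoint circular arcs. Choose arcs $a_1,a_3$ in $\{|w|\le1-\sigma/2\}$ so that $a_0a_1a_2a_3$ is a smooth closed immersed curve. We can arrange that each of $a_1,a_3$, extended by its two adjacent ends, converges smoothly to an embedded arc.

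Lift this curve to $\Sigma\times S_\sigma$ by giving $a_k$ the height $k\sigma/4$, except on the four ends. On each end let the height increase from one level to the next, with a fixed smooth profile. This defines $K$. Property (ii) and the bounds on length and derivatives are clear.

Two points whose heights differ by less than $\sigma/4$ both lie over one spiral, or both over one extended arc. Consecutive turns of a spiral are at least $c\sigma$ apart. So any two points of $K$ at distance at most $c\sigma$ are joined by a subarc of comparable length. With the curvature bound and the distance to $\partial\Sigma$, this gives embeddedness and the thickness bound.

Finally, the height is nondecreasing and has degree one. After a small isotopy, $K$ is the graph of a map from $S_\sigma$ to the open disc. Contracting this map proves (i). ∎

### 3.3 Restoring the topology

**Proposition 8.** *There is a constant $C_0$ such that, for all large $L$, the solid torus $S_L\times D_1$ has a metric $G_L$, equal to $ds^2+|dz|^2$ near the boundary, with*
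$$\kappa(G_L)\le C_0/L,\qquad\operatorname{diam}(G_L)\le C_0 .$$

*Proof. Step 1.* Put $\sigma=1/L$. Apply Lemma 5 to $K$ with $\rho=1$, $\eta=0$ and $r=c\sigma$, taking $\nu_1$ tangent to $\Sigma$. After rescaling by $r^{-2}$, we obtain a $C\sigma$-tube around $K$. Straighten it, and replace its inner part by a solid torus from Lemma 6 with $\varepsilon=\sigma$. Then rescale by a fixed factor so that $\partial\Sigma$ has length $L$.

The resulting manifold has $\kappa\le C/L$. Its diameter is at most $C$, by Lemmas 6 and 7(ii). Its boundary is the flat torus $S_L\times S_1$, with a product collar. Denote the classes of these two factors by $\mathfrak l$ and $\mathfrak m$.

By Lemma 7(i), the complement of the tube is a torus times an interval. Across this product, the meridian of $K$ corresponds to $\pm\mathfrak l$, and its longitude to $\mathfrak m+j\mathfrak l$, for some integer $j$ independent of $N$. So the filled manifold is a solid torus in which $\mathfrak m+(j\pm N)\mathfrak l$ bounds a disc. For every integer $k$ with $|k|$ large, we thus have such a solid torus $Y_k$ with meridian $\mathfrak m+k\mathfrak l$.

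*Step 2.* Take polar coordinates $(u,\varphi)$, with $u\le1/4$, around each of the points $\pm1/2\in D_1$. Replace the flat metric there by $du^2+f(u)^2d\varphi^2$, where $f$ is obtained by convexly smoothing the corner of $\max\{u,1/(2\pi)\}$. This gives a pair of pants $\Pi$ of nonpositive curvature. Its two inner boundary circles $\{u=0\}$ have length $1$ and product collars.

Glue $Y_k$ and $Y_{-k}$ to the inner boundary tori of $S_L\times\Pi$, matching $\mathfrak l$ with $S_L$ and $\mathfrak m$ with the $\varphi$-circles. The result $W$ is smooth and has $\kappa\le C/L$. Every point is at bounded distance from $Y_k$, so $\operatorname{diam}W\le C$.

It remains to identify $W$. Choose a smooth map $\omega:\Pi\to\mathbb R/\mathbb Z$ that vanishes near the outer boundary and has degrees $1$ and $-1$ on the two $\varphi$-circles. This is possible because the degrees add up to zero. The diffeomorphism
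$$(s,z)\mapsto(s+kL\,\omega(z),\,z)$$
of $S_L\times\Pi$ sends the two classes $\mathfrak m$ to $\mathfrak m+k\mathfrak l$ and $\mathfrak m-k\mathfrak l$. A diffeomorphism between boundaries of solid tori that matches their meridians extends to the solid tori. We therefore obtain a diffeomorphism $S_L\times D_1\to W$ that is the identity near the boundary. Let $G_L$ be the pullback of the metric of $W$. ∎

Given a family of tubes, a *chain of $k$ steps* is a sequence $x_0,\dots,x_k$ in which consecutive points are at distance at most $1$ or lie on a common orbit.

**Proposition 9.** *Let $(M,g)$ be closed, with $|\mathrm{Rm}|\le\delta$, and suppose that finitely many disjoint $\delta$-tubes are given. If $\delta$ is small, there is a metric $\hat g$ on $M$ with $\kappa(\hat g)\le C\delta$, for which the endpoints of any chain of $k$ steps are at distance at most $Ck$. The constants depend only on $n$.*

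*Proof.* Straighten each tube, and give its inner part the metric $G_L+g_P$. Since $1/L\le\delta$, the curvature bound follows from Proposition 8. Two points on one orbit are now at distance at most $C_0$.

Consider a path of $g$-length at most $1$. The collars $S_L\times(D_2\setminus D_1)\times P$ have width greater than $1/2$. So the path meets at most one inner part, and it stays in that tube between its first and last points in the inner part. The $P$-coordinates of these two points are at distance at most $2$, so their $\hat g$-distance is at most $C_0+2$. The rest of the path has $\hat g$-length at most $2$. ∎

## 4 Filling a manifold with tubes

Fix a closed connected Riemannian manifold $(M,g)$ of dimension $n\ge3$. We seek disjoint tubes for $r^{-2}g$, with $\delta\to0$ as $r\to0$, such that any two points are joined by a chain with a bounded number of steps.

**Definition 10.** A *slab* is a smoothly embedded copy of $V\times[0,1]$ in $M$, where $V$ is a compact connected $(n-1)$-manifold with smooth, possibly empty, boundary. Its *slices* are the sets $V\times\{t\}$.

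### 4.1 Tubes in a slab

**Proposition 11.** *For every slab there is a constant $C$ with the following property. For all small $r$, the interior of the slab contains finitely many disjoint $C\sqrt r$-tubes for the metric $r^{-2}g$, such that any two points of the same slice are joined by a chain of at most $C$ steps.*

*Proof. Step 1: families of circles in $V$.* Let
$$H=\{y\in\mathbb R^{n-2}:|y|\le2,\ y_1\ge0\},\qquad H'=H\cap\{|y|\le1\}.$$
A *box* is an embedding of $S_1\times H$ in $V$, with coordinates $(\theta,y)$. Its *core* is the image of $S_1\times H'$. Its *flow* is $\phi^\tau(\theta,y)=(\theta+\tau,y)$.

For every $q\in\partial V$ there is a box whose core is a neighborhood of $q$ in $V$, and whose flow carries $q$ to an interior point. To see this, use a half-space chart $\{x_1\ge0\}$ centered at $q$. In the $(x_1,x_2)$ half-plane take a small smooth convex closed curve with a flat side on $\{x_1=0\}$, centered at $q$. Let $\theta$ parametrize the curve. Up to a common scale factor, let $y_1$ be the inward distance from the curve, and let the other $y_i$ be the remaining coordinates.

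For every interior point $q$, affine images of this model give $n-1$ boxes whose cores contain $q$ in their interiors and whose flows are linearly independent at $q$. By the inverse function theorem, $q$ has a neighborhood $U_q$ such that any $x,x^*\in U_q$ satisfy
$$x^*=\phi_{n-1}^{\tau_{n-1}}\circ\dots\circ\phi_1^{\tau_1}(x),\qquad|\tau|\le \min\{1,C\,d_V(x,x^*)\}, \tag{3}$$
for some $\tau$. Here $d_V$ is any fixed Riemannian distance on $V$. We can require all intermediate points to lie in a compact set interior to all these cores.

Choose a neighborhood $U'_q\Subset U_q$ of each interior point $q$. For $q\in\partial V$, choose a neighborhood $U'_q$ in the core of its box, whose closure is carried by some time of the flow into one of the interior sets $U'_{q'}$. Finitely many of the sets $U'_q$ cover $V$. We keep the finitely many boxes that they involve. These choices do not depend on $r$.

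*Step 2: packets.* Put
$$\sigma=Ar,\qquad\rho=\sqrt\sigma,$$
where the constant $A$ is fixed in Step 3.

Fix a large smooth convex body in $\{\xi\in\mathbb R^{n-2}:\xi_1\ge0\}$, with a flat face on $\{\xi_1=0\}$ around the origin. Let $P_u$ be its inner parallel hypersurface at distance $u\in[0,1]$. If the body is large enough, $P_u$ is smooth and, writing $\xi=(\xi_1,\xi')$,
$$\{\xi_1=u,\ |\xi'|\le1\}\subset P_u\subset\{\xi_1\ge u\}. \tag{4}$$
For $n=3$, take the interval $[0,4]$ and $P_u=\{u,4-u\}$.

Fix a box, a point $y\in H'$ and a height $t$. Along the circle $\theta\mapsto(\theta,y,t)$, apply the Gram–Schmidt process for $g$ to $\partial_\theta,\partial_{y_{n-2}},\dots,\partial_{y_1}$, in this order. This gives unit normals $e_{n-2},\dots,e_1$ to the circle, tangent to the slice, with
$$dy_1(e_1)\ge c,\qquad dy_1(e_i)=0\quad(i>1). \tag{5}$$
In the coordinates of the box, define
$$\Psi(\theta,\xi)=(\theta,y)+\sum_i\xi_ie_i(\theta).$$

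By compactness, $\Psi$ is a diffeomorphism onto its image in $S_1\times\mathbb R^{n-2}$ for $\xi$ in a fixed small ball. The derivatives of $\Psi$ and $\Psi^{-1}$ are bounded uniformly in $y$ and $t$. By (5), $\Psi$ takes the part $\xi_1\ge0$ into the box. We regard it there as a map into the slice at height $t$.

The *packet* at $(y,t)$ is the collection of submanifolds
$$\Psi(S_1\times\rho P_u),\qquad\rho u\in\{\sigma,2\sigma,\dots\},\quad u\le1. \tag{6}$$
They have codimension two in $M$.

Let $s$ be arclength on the circle. At $\xi=0$ the pullback of $g$ by $\Psi$ is $ds^2+|d\xi|^2$. So the metric induced on each submanifold (6) is $C\rho$-close to the product of $ds^2$ with the Euclidean metric of $\rho P_u$. The normal within the slice and the normal to the slice form a normal frame. Since the $P_u$ form a compact smooth family, conditions (i) and (ii) of Lemma 5 hold with $\eta=C\rho$, and the thickness is at least $c\rho$.

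For small $r$, the $2r$-neighborhood of each submanifold (6) is therefore a $C(\rho+r/\rho)$-tube for $r^{-2}g$, that is, a $C\sqrt r$-tube. We record three further properties.

(a) The orbits are the curves $\theta\mapsto\Psi(\theta,\xi)$. Their velocity is $\partial_\theta+O(\rho)$.

(b) The packet is contained in $\{(\theta',y',t):|y'-y|\le C_1\rho,\ y'_1\ge c\sigma\}$.

(c) There is $c_1>0$ such that every point $(\theta',y',t)$ with $|y'-y|\le c_1\rho$ and $y'_1\ge y_1$ is within distance $C\sigma$ of the packet.

Properties (a) and (b) follow from the definition of $\Psi$, (4) and (5). For (c), the point equals $\Psi(\theta,\xi)$ with $|\xi|\le\rho$, and $\xi_1\ge0$ by (5). By (4), changing $\xi_1$ by at most $\sigma$ moves it onto the packet.

*Step 3: interleaving.* In each box, use the points $y\in H'\cap(c_2\rho\mathbb Z)^{n-2}$, with $c_2=c_1/\sqrt n$. Rounding the coordinates of any $y'\in H'$ toward zero gives such a point $y$ satisfying the conditions in (c).

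Color these lattice points by their residues modulo a fixed large integer, so that distinct points of one color are at least $3C_1\rho$ apart. Use different colors for different boxes. The total number $Q$ of colors is independent of $r$ and $A$. Label them $0,\dots,Q-1$.

For each lattice point $y$ of color $j$, take the packets at the heights
$$t=k\sigma\in[\sigma,1-\sigma],\qquad k\equiv j\pmod Q.$$
The submanifolds obtained are at mutual distance at least $c\sigma$. Indeed, different heights differ by at least $\sigma$. Different packets at the same height are separated by (b). Within a packet, the spacing in $\xi$ is $\sigma$. By (b) and the choice of heights, they are also at distance at least $c\sigma$ from the boundary of the slab.

This constant $c$ does not depend on $A$. Taking $A>4/c$ makes the tubes disjoint and contained in the interior of the slab.

*Step 4: chains.* Let $x$ be in the core of a box, let $|\tau|\le1$, and let $t\in[0,1]$. By (c) and Step 3, the point $(x,t)$ is within $g$-distance $C\sigma$ of a packet of that box. Go to that packet, advance by $\tau$ along an orbit, and return to height $t$. Since $\sigma/r=A$, this is a chain of at most $C$ steps for $r^{-2}g$. By (a), its endpoint $(x',t)$ satisfies
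$$d_V(x',\phi^\tau x)\le C(\rho|\tau|+\sigma). \tag{7}$$

Now let $q$ be interior and $x,x^*\in U'_q$. Apply (7) successively to the flows in (3), which are Lipschitz. We reach a point $(x',t)$ with
$$d_V(x',x^*)\le C\big(\rho\,d_V(x,x^*)+\sigma\big)\le C\rho .$$
For small $r$ we have $x'\in U_q$, so we may repeat the procedure from $x'$. We reach $(x'',t)$ with
$$d_V(x'',x^*)\le C(\rho^2+\sigma)\le C\sigma .$$
Hence $(x,t)$ and $(x^*,t)$ are joined by a chain of at most $C$ steps.

If $q\in\partial V$, one application of (7) takes every point of $U'_q$ into $U'_{q'}$, and the same conclusion follows. As $V$ is connected and the cover is finite, the proposition is proved. ∎

### 4.2 Decomposition into slabs

Tubes in slabs with disjoint interiors cannot meet. It remains to find such slabs, with slices that connect the whole manifold.

**Lemma 12.** *The manifold $M$ is a finite union of slabs with disjoint interiors, with the following property. For some integer $J$, any two points of $M$ are joined by a sequence of at most $J$ slices, in which consecutive slices intersect.*

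*Proof.* We first find a decomposition, ignoring the last property. Take a Morse function $f$ with distinct critical values. Near a critical point with value $v$, choose coordinates in which $f=v+|x|^2-|y|^2$. Use the gradient of $f$ for an auxiliary metric that is Euclidean in these charts. Over a closed interval of regular values, the gradient flow identifies each component of the preimage with a slab.

It remains to treat $f^{-1}[v-\varepsilon,v+\varepsilon]$ for small $\varepsilon$. At a local extremum, the component containing the critical point is a round ball, and the other components are slabs. Otherwise consider
$$B=\{|f-v|\le\varepsilon,\ |x||y|\le\varepsilon\}.$$
The gradient flow preserves $|x||y|$. So it identifies the closure of $f^{-1}[v-\varepsilon,v+\varepsilon]\setminus B$ with a finite union of slabs.

The set $B$ is star-shaped. Its boundary consists of three faces, on which respectively $f=v+\varepsilon$, $f=v-\varepsilon$ and $|x||y|=\varepsilon$. Each face is a compact hypersurface with smooth boundary, transverse to the rays from the origin. Radial segments therefore divide the part of $B$ outside a small round ball into slabs.

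A round ball is itself a union of four slabs. One is a small central cylinder, the product of an $(n-1)$-disc and an interval. The other three are swept out by radial segments from its top, bottom and side to the sphere. This completes the decomposition.

We now subdivide each slab $V\times[0,1]$. Choose disjoint shells $A_0,A_1\cong S^{n-2}\times[0,1]$ in the interior of $V$, and put $I_0=[0,\frac12]$ and $I_1=[\frac12,1]$. The components of $(V\setminus\operatorname{int}A_i)\times I_i$ are slabs, whose slices we call horizontal. We regard
$$A_i\times I_i\cong(S^{n-2}\times I_i)\times[0,1]$$
as a slab with slices $S^{n-2}\times I_i$, which we call vertical.

Since $V$ is connected, every horizontal slice in $V\times I_i$ meets a vertical one. Every vertical slice in $V\times I_i$ meets $A_i\times\{\frac12\}$. This last set lies in a single horizontal slice of $V\times I_{1-i}$, because $A_i$ is connected and disjoint from $A_{1-i}$. So any two points of $V\times I_i$ are joined by at most five slices. Finitely many such closed sets cover the connected manifold $M$, which proves the lemma. ∎

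## 5 General consequences of the construction

**Theorem 13.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. For every $\varepsilon>0$ there is a smooth Riemannian metric $\hat g$ on $M$ with*
$$\kappa(\hat g)\le\varepsilon,\qquad\operatorname{diam}(M,\hat g)\le1 .$$

*Proof.* Fix any metric $g$ and a decomposition as in Lemma 12. Apply Proposition 11 to all the slabs with the same small $r$. This gives disjoint $C\sqrt r$-tubes for the metric $r^{-2}g$, whose own curvature is $O(r^2)$. Any two points of $M$ are joined by a chain of at most $CJ$ steps.

Proposition 9 gives a metric on $M$ with $\kappa\le C\sqrt r$ and diameter at most $C$, where $C$ is independent of $r$. Rescale it by $C^{-2}$ and take $r$ small. ∎

Corollary 1 follows by rescaling. To pass to the heat kernel, we use the gluing argument of [Mo, BBN] with both endpoints as parameters.

**Proposition 14.** *A metric on a closed connected manifold satisfies (2) if and only if it is nonfocal. In that case, near each point of $M\times M$ there are smooth functions $E_1,\dots,E_m$, with $\min_jE_j=d^2/4$, and smooth positive functions $b_1,\dots,b_m$, such that, uniformly as $t\to0$,*
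$$p_t(x,y)=t^{-n/2}\sum_{j=1}^m\big(b_j(x,y)+O(t)\big)e^{-E_j(x,y)/t}. \tag{8}$$

*Proof.* By (1), a metric satisfying (2) is nonfocal. Conversely, assume that the metric is nonfocal and fix $(x_0,y_0)$. By Theorem 3(iii), the absolute minima of $h_{x_0,y_0}$ are nondegenerate, so there are finitely many. None lies in the cut locus of $x_0$ or of $y_0$.

Choose small disjoint coordinate balls $B_1,\dots,B_m$ around these minima. For $(x,y)$ near $(x_0,y_0)$, the function $h_{x,y}$ is smooth and uniformly convex on each $B_j$. It has an interior minimum there, whose value $E_j(x,y)$ is smooth by the implicit function theorem. Outside the balls, $h_{x,y}\ge d^2(x,y)/4+2\eta$ for some fixed $\eta>0$. In particular $\min_jE_j=d^2/4$.

Write
$$p_t(x,y)=\int_Mp_{t/2}(x,z)\,p_{t/2}(z,y)\,d\mu(z).$$
By Theorem 3(i), the complement of the balls contributes $O(e^{-(d^2/4+\eta)/t})$. On each ball, Theorem 3(ii) shows that the integrand is
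$$(2/t)^ne^{-h_{x,y}(z)/t}\big(c_0(x,z)c_0(z,y)+O(t)\big).$$
Laplace's method with parameters gives (8). Compactness of $M\times M$ then gives (2) for $t\le t_0$, for some $t_0>0$. For $t_0\le t\le1$ it follows from the continuity and positivity of $p_t$. ∎

*Proof of Corollary 2.* By Myers' theorem, no metric on $S^2$ is nonfocal. So (ii) fails on $S^2$, and by Proposition 14 so does (i).

On every other $M$ we find a metric for which
$$\max\{\sup\sec,\,0\}\cdot\operatorname{diam}^2<\pi^2. \tag{9}$$
For $n\ge3$, use Corollary 1. On $\mathbb{RP}^2$, use the round metric. On the remaining surfaces and on the circle, use a flat or hyperbolic metric.

Condition (9) is open in the $C^2$ topology. By Rauch's comparison theorem it implies that the metric is nonfocal. This proves (ii), and (i) follows from Proposition 14. ∎

## 6 Examples

### 6.1 Spheres and other simply connected manifolds

On the round sphere $S^n$, the heat kernel between antipodal points has order $t^{-(n-1/2)}e^{-d^2/4t}$. This is the largest order possible [BBN]. For $n\ge3$, Corollary 2 gives an open set of metrics on $S^n$ with the smallest possible order at every pair of points.

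Corollaries 1 and 2 apply equally to exotic spheres, to $\mathbb{CP}^2$ and to the K3 surface. In particular, neither the Euler characteristic, nor the Pontryagin numbers, nor the smooth structure obstructs almost nonpositive curvature.

### 6.2 Limits of the theorem

The dimension assumption in Theorem 13 is necessary. Condition (9) cannot hold on $S^2$, by Myers' theorem. Passing to the double cover shows that Theorem 13 also fails on $\mathbb{RP}^2$.

One cannot add a lower curvature bound independent of $\varepsilon$. Fukaya and Yamaguchi [FY] proved that a closed $n$-manifold with $-1\le\sec\le\varepsilon(n,D)$ and diameter at most $D$ is aspherical. In our construction, the large negative curvature is concentrated in the fillings of Lemma 6.
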